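# On the concentration of solutions to the Abelian Higgs equations away from self-dual coupling

Claude

*Autonomous unpublished manuscript*

ABSTRACT

This paper describes the limits of bounded energy sequences of solutions to the Abelian Higgs (magnetic Ginzburg–Landau) equations in dimension $n\ge 3$ when the coupling constant $\lambda$ differs from its self-dual value 1. If $\frac13<\lambda<3$, then the energy concentrates on a closed, rectifiable set of codimension 2 that is in equilibrium for a positive tangential stress. This set is a geodesic network when $n=3$. If $n\ge4$ and $1<\lambda<3$, then the limit energy measure need not come from a stationary varifold.

# 1. Introduction

Theorem 1.1 below, the main result of this paper, says where the energy of a solution to the Abelian Higgs equations goes when the vortex width tends to zero. Pigati and Stern [PS] answered this question for one value of the coupling constant, the self-dual value, at which the energy obeys a sharp monotonicity formula. No such formula is known at any other value. Theorem 1.1 covers an interval of couplings that includes superconductors of both type I and type II. A similar lack of monotonicity arises in Taubes's work [T] on U(1) Seiberg–Witten systems.

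## a) The Abelian Higgs equations

Let $X$ be a Riemannian manifold of dimension $n\ge3$ and let $E\to X$ be a Hermitian line bundle. Fix positive numbers $\lambda$ and $\varepsilon$. A Hermitian connection $A$ on $E$ and a section $a$ of $E$ have energy density

$$e=|\nabla_Aa|^2+\varepsilon^2|F_A|^2+W,\qquad W=\tfrac{\lambda}{4\varepsilon^2}(1-|a|^2)^2.\tag{1.1}$$

Write $\omega=iF_A$ and $J=\langle\nabla_Aa,ia\rangle$, where $\langle\,,\rangle$ is the real inner product. The critical points of $\int e$ are the solutions to

$$\nabla_A^\dagger\nabla_Aa=\tfrac{\lambda}{2\varepsilon^2}(1-|a|^2)a\qquad\text{and}\qquad \varepsilon^2d^\dagger\omega=J.\tag{1.2}$$

The stress tensor of a solution is given in an orthonormal frame by

$$T_{ij}=e\,\delta_{ij}-2\langle\nabla_{A,i}a,\nabla_{A,j}a\rangle-2\varepsilon^2\omega_{il}\omega_{jl}.\tag{1.3}$$

It has zero divergence. (The computation in Section 4 of [PS] is valid for any $\lambda$.) On $\mathbb R^n$ this implies that

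$$\frac{d}{dr}\Big(r^{2-n}\!\int_{B_r}e\Big)=2r^{2-n}\!\int_{\partial B_r}\big(|\nabla_{A,r}a|^2+\varepsilon^2|\omega(\partial_r,\cdot)|^2\big)+2r^{1-n}\!\int_{B_r}\big(W-\varepsilon^2|F_A|^2\big).\tag{1.4}$$

When $\lambda=1$, the maximum principle shows that the last integrand is non-negative up to a harmless error. The theory in [PS] rests on this fact. When $\lambda\neq1$, that integrand changes sign even for a straight vortex.

## b) Sequences with bounded energy

Set $L=\max(\lambda,\lambda^{-1})$, and let $\mathcal H^{m}$ denote $m$-dimensional Hausdorff measure.

**Theorem 1.1**: *Suppose that $X$ is closed and that $\frac13<\lambda<3$. There is a number $\kappa>1$, depending only on $X$ and $\lambda$, for which the following holds. Let $\{(\varepsilon_k,A_k,a_k)\}$ be a sequence of solutions to (1.2) with $\varepsilon_k\to0$ and $\sup_k\int_Xe_k<\infty$. After passing to a subsequence, $e_k\,d\mathrm{vol}$ converges weakly to a measure $\nu$ whose support $Z$ has the properties below.*

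- *If $x\in Z$ and $r\le\kappa^{-1}$, then $\nu(B_r(x))\ge\kappa^{-1}r^{n-2}$.*
- *The set $Z$ is $(n-2)$-rectifiable, and $\nu=\Theta\,\mathcal H^{n-2}|_Z$ with $\Theta\ge\kappa^{-1}$.*
- *The sets $\{|a_k|^2\le1-\kappa^{-1}\}$ converge to $Z$ in the Hausdorff sense. On compact subsets of $X-Z$, both $1-|a_k|^2$ and $e_k$ tend to zero exponentially in $1/\varepsilon_k$.*
- *The stress tensors converge weakly to a divergence free tensor valued measure $\tau\nu$. At $\nu$-almost every point, $\tau$ annihilates the normal plane to $Z$, and its eigenvalues on the tangent space lie in $\big[\frac{3-L}{1+L},1\big]$.*

The proof is in Section 6. No stability or minimizing property is assumed.

If $\lambda=1$, then the last bullet says that $\tau$ is the projection to the tangent space, so $\nu$ is the weight of a stationary varifold. This recovers part of Theorem 1.1 in [PS].

If $n=3$, then for each $\lambda\in(\frac13,3)$ the measure $(\operatorname{tr}\tau)\nu$ is the weight of a stationary 1-varifold whose density is bounded away from zero. By the theorem of Allard and Almgren [AA], $Z$ is then a geodesic network: it is locally a geodesic arc outside a closed $\mathcal H^1$-null set.

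Remark 1.2 of [PS] singles out the case $\lambda\ne1$ and notes how strongly the analysis there seems to depend on self-duality. The later regularity theory, for example [DHP], [NW] and [BGH], is also for $\lambda=1$. To my knowledge, neither of the first two bullets was known for general solutions at any $\lambda\neq1$.

## c) Entire solutions

The estimate behind Theorem 1.1 is local, and a weaker version holds for every coupling. Throughout the paper,

$$p=2\ \text{ if }\ \tfrac13<\lambda<3,\qquad p=3\ \text{ for all other }\lambda>0.\tag{1.5}$$

**Theorem 1.2**: *Given $n\ge3$ and $\lambda>0$, there is a number $\kappa>1$ such that every solution to the $\varepsilon=1$ version of (1.2) on $\mathbb R^n$ either has $e\equiv0$ or obeys*

$$\liminf_{R\to\infty}R^{p-n}\int_{B_R}e\ge\kappa^{-1}.$$

The exponent is optimal when $p=2$, as shown by the product of a planar vortex with $\mathbb R^{n-2}$. By comparison, (1.4) alone gives only the growth rate $R^{n-4}$.

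## d) The failure of stationarity when $\lambda>1$

The tensor $\tau$ in Theorem 1.1 cannot in general be replaced by the tangential projection.

**Theorem 1.3**: *Let $X$ be the product of two round unit 2-spheres, and suppose that $1<\lambda<3$. There is a sequence as in Theorem 1.1 whose limit $\nu$ is not the weight of any stationary 2-varifold.*

Products with a torus give examples in all dimensions $n\ge4$. Thus the concentration and rectifiability assertions of [PS] survive a change of coupling, but the stationarity assertion fails for couplings arbitrarily close to 1. The example is modeled on two vortices that wind around each other with pitch of order $\varepsilon$. Helical filaments without a magnetic field were constructed in [DDMR], and the effect of tangential oscillations on limit measures is discussed by Bethuel [Be] for planar Allen–Cahn systems.

Two questions are not decided here. One is whether Theorem 1.1 holds for any $\lambda$ outside $(\frac13,3)$. The other is whether $\nu$ is always stationary when $\lambda<1$.

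## e) The contents of the paper and a preview of the proof

The sections are as follows.

1. Introduction
2. Pointwise bounds
3. The average size of $F_A$
4. An entropy inequality
5. Power law bounds for the energy
6. Proof of Theorem 1.1
7. Proof of Theorem 1.3

The difficulty in (1.4) has a close relative in [T], where part of the curvature enters the stress identity with no sign and spoils the monotonicity of a frequency function. Taubes's remedy is to prove a power law bound instead of monotonicity. He uses the linearity of the U(1) curvature to separate the part that the section controls from a remainder. He takes local averages so that the bad terms can be integrated by parts. He also uses the Higgs mechanism to turn smallness on one ball into greater smallness on a smaller ball.

The proof here has similar features, although no theorem from [T] is invoked. Set $\varepsilon=1$ and $h=\frac12(1-|a|^2)$.

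OBSERVATION 1: *The function $h$ bounds the energy density pointwise, and it decays exponentially away from the vortices.*

This is the Higgs mechanism. It is proved in Section 2.

OBSERVATION 2: *On average, $|F_A|^2$ is at most $LW$. If $L<3$, then local averages of $T$ have positive trace on every 3-plane, and so they have rank at least $n-2$.*

This is the subject of Section 3. For $\lambda\le1$, the curvature bound comes from the classical comparison of $|F_A|$ with $h$ (see [JT]). For $\lambda>1$, no pointwise bound of $|F_A|$ by a multiple of $h$ can hold, because $h$ decays faster than $F_A$. The averaged bound for that case, Proposition 3.1, is the main new estimate.

OBSERVATION 3: *Because of this rank condition, the entropy of $h$ changes under the heat flow no faster than that of a measure of codimension 2, up to a bounded total error.*

Section 4 proves this. The use of entropy along the heat flow to limit the concentration of measures that obey a first order equation is due to De Philippis, Gennaioli, Pigati and Rindler [DGPR]; see also Firester and Tsiamis [FT] for related non-concentration theorems. The qualitative antecedent is [ADHR]. The rank condition here holds only after averaging, so Section 4 gives a complete proof of the version that is needed.

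OBSERVATION 4: *If a ball is centered on a vortex and the scale invariant integral of $h$ over it is small, then the same integral over the ball of one quarter the radius is smaller still.*

Iterating this down to the vortex width gives a contradiction. The result is the density bound of Section 5.

## f) Conventions

All solutions are smooth. Repeated indices are summed, and $|\omega|^2=\sum_{i<j}\omega_{ij}^2$. The Laplacian $d^\dagger d$ is the non-negative one. Differential inequalities for Lipschitz functions are meant in the weak sense.

The symbols $\kappa$ (in statements) and $c_0$ (in proofs) denote numbers greater than 1 that depend only on $n$ and $\lambda$, unless another dependence is indicated. The value of $c_0$ may increase from line to line. The local maximum principle, the Harnack inequalities and interior elliptic estimates are used as stated in Chapters 8 and 9 of [GT]. Finally,

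$$\ell=\max(1,\lambda)\quad\text{and}\quad\mu=\min(1,\lambda),\qquad\text{so that }L=\ell^2/\lambda .$$

# 2. Pointwise bounds

Multiplying the metric by $\varepsilon^{-2}$ changes $\varepsilon$ to 1 and preserves the quantities $r^{2-n}\int_{B_r}e$. Sections 2–5 therefore take $\varepsilon=1$.

Let $B_R$ be the ball of radius $R$ about the origin in $\mathbb R^n$, with a smooth metric $g$, and let $g_0$ be the Euclidean metric. Given $\sigma\in(0,1)$, call a solution on $B_R$ *$\sigma$-tame* when

$$R\ge\sigma^{-1},\qquad|g-g_0|+R|\partial g|+R^2|\partial^2g|\le\sigma,\qquad|a|\le1,\qquad\int_{B_R}e\le\sigma^2R^n.\tag{2.1}$$

For such a solution, $0\le h\le\frac12$ and $e=|\nabla_Aa|^2+|F_A|^2+\lambda h^2$.

## a) Differential identities

The formulas in this subsection are those of Sections 2 and 3 of [PS] with $\lambda$ inserted. The inner product of $a$ with the first equation in (1.2) gives

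$$d^\dagger dh+\lambda|a|^2h=|\nabla_Aa|^2.\tag{2.2}$$

Define the 2-form $\psi$ by $\psi_{ij}=2\langle i\nabla_{A,i}a,\nabla_{A,j}a\rangle$. Then

$$dJ=\psi-|a|^2\omega\qquad\text{and}\qquad|\psi|\le|\nabla_Aa|^2.\tag{2.3}$$

The Hodge Laplacian of $\omega$ is $dJ$. The Weitzenböck formula and Kato's inequality therefore give

$$d^\dagger d|F_A|+|a|^2|F_A|\le|\nabla_Aa|^2+c_0\sigma R^{-2}|F_A|.\tag{2.4}$$

The term $|\nabla_Aa|^2$ cancels when (2.2) is subtracted from (2.4). Thus the remainder $\xi=|F_A|-h$ obeys

$$d^\dagger d\xi+|a|^2\xi\le(\lambda-1)|a|^2h+c_0\sigma R^{-2}|F_A|.\tag{2.5}$$

Differentiating the first equation in (1.2) leads to

$$\tfrac12d^\dagger d|\nabla_Aa|^2+|\nabla_A\nabla_Aa|^2+\lambda|dh|^2+|J|^2=\lambda h|\nabla_Aa|^2+2\langle\omega,\psi\rangle-\mathrm{Ric}(\nabla_Aa,\nabla_Aa).$$

Since $|dh|^2+|J|^2=|a|^2|\nabla_Aa|^2$, it follows that

$$\tfrac12d^\dagger d|\nabla_Aa|^2\le\big(-\mu|a|^2+\lambda h+2|F_A|+c_0\sigma\big)|\nabla_Aa|^2.\tag{2.6}$$

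## b) Bounds in terms of $h$

**Lemma 2.1**: *There is a number $\kappa$ such that, if $\sigma\le\kappa^{-1}$, then every $\sigma$-tame solution obeys $\xi\le\frac12(\ell-1)+\kappa\sigma$ on $B_{7R/8}$.*

***Proof of Lemma 2.1***: Let $y$ be the positive part of $\xi-\frac12(\ell-1)$. Where $y>0$, one has $\xi\ge(\lambda-1)h$ and $|F_A|\le y+\frac12\ell$. Hence (2.5) implies that $d^\dagger dy\le c_0\sigma R^{-2}(y+1)$. The local maximum principle bounds $y$ on $B_{7R/8}$ by

$$c_0\Big(R^{-n}\int_{B_R}y^2\Big)^{1/2}+c_0\sigma.$$

This is at most $c_0\sigma$ because $y^2\le|F_A|^2\le e$. ∎

**Lemma 2.2**: *There is a number $\kappa$ such that every $\kappa^{-1}$-tame solution obeys $e+|dh|\le\kappa h$ on $B_{3R/4}$.*

***Proof of Lemma 2.2***: Lemma 2.1 gives $|F_A|\le c_0$ on $B_{7R/8}$. Each of the three steps below shrinks the radius by a bounded amount, which is harmless because $R$ is large.

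Step 1: By (2.6), $d^\dagger d|\nabla_Aa|^2\le c_0|\nabla_Aa|^2$. Consequently

$$|\nabla_Aa|^2(x)\le c_0\int_{B_1(x)}|\nabla_Aa|^2\le c_0\int_{B_2(x)}h\le c_0h(x).$$

The first inequality is the local maximum principle. The second comes from integrating (2.2) against a cut-off function. The third is the weak Harnack inequality, which applies because $h\ge0$ and $d^\dagger dh+\lambda h\ge0$.

Step 2: Step 1 and (2.2) give $|d^\dagger dh|\le c_0h$. The Harnack inequality and the interior gradient estimate then give $|dh|\le c_0h$.

Step 3: It remains to bound $|F_A|^2(x)$ by $c_0h(x)$. This needs proof only when $h(x)$ is small. In that case Step 2 gives $h\le c_0h(x)\le\frac14$ on $B_1(x)$, and so $\omega=-d(|a|^{-2}J)$ there. Let $\chi$ be a cut-off function for this ball that equals 1 on $B_{1/2}(x)$. Since $d^\dagger\omega=J$,

$$\int\chi^2|\omega|^2=-\int|a|^{-2}\langle J,d^\dagger(\chi^2\omega)\rangle\le c_0\int\chi|d\chi||\omega||J|.$$

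As $|J|^2\le c_0h(x)$ on $B_1(x)$, the integral of $|F_A|^2$ over $B_{1/2}(x)$ is at most $c_0h(x)$. Also, (2.4) gives $d^\dagger d|F_A|\le c_0h(x)+c_0|F_A|$ on this ball. The local maximum principle now gives $|F_A|^2(x)\le c_0h(x)$. ∎

## c) The Higgs mechanism

**Lemma 2.3**: *There are numbers $\kappa$ and $h_*\in(0,\frac14)$, depending only on $n$ and $\lambda$, such that every $\kappa^{-1}$-tame solution has the two properties below.*

- *If $h<h_*$ on a ball $B_d(x)\subset B_{3R/4}$, then $h(x)\le\kappa\exp(-d/\kappa)$.*
- *If $2\le r\le\frac12R$, then $\int_{B_{r/2}}\sqrt h\le\kappa\big(1+\int_{B_r}h\big)$.*

***Proof of Lemma 2.3***: By (2.6) and Lemma 2.2, if $h_*$ and $\sigma$ are small, then $d^\dagger d|\nabla_Aa|^2\le-\mu|\nabla_Aa|^2$ where $h<h_*$. With (2.2), this shows that the function $q=h+\frac2\mu|\nabla_Aa|^2$ obeys $d^\dagger dq+\frac\mu2q\le0$ on the same set. It also obeys $q\le c_0$. If $\gamma>0$ is small, then

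$$y\mapsto c_0\exp\big(\gamma(\sqrt{1+|y-x|^2}-d)\big)$$

is a supersolution for $d^\dagger d+\frac\mu2$ that dominates $q$ on $\partial B_d(x)$. The first bullet follows from the maximum principle.

For the second bullet, choose a maximal 1-separated set $\{z_i\}$ in $\{h\ge h_*\}\cap B_{3r/4}$. Since $|dh|\le c_0h$, each of the disjoint balls $B_{1/2}(z_i)$ contributes at least $c_0^{-1}$ to $\int_{B_r}h$. There are therefore at most $c_0\int_{B_r}h$ such points. If $x\in B_{r/2}$, then the first bullet gives

$$\sqrt{h(x)}\le c_0\exp(-r/c_0)+c_0\sum_i\exp(-|x-z_i|/c_0).$$

Integrate this over $B_{r/2}$. ∎

# 3. The average size of $F_A$

This section proves the averaged substitute for the inequality $|F_A|^2\le W$, and then applies it to the stress tensor.

## a) The curvature inequality

**Proposition 3.1**: *Given $b>\ell$, there is a number $\kappa_b$ such that the following holds. If $\sigma\le\kappa_b^{-1}$, then every $\sigma$-tame solution obeys*

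$$\int\chi^2|F_A|^2\le b^2\int\chi^2h^2+\kappa_b\int(|d\chi|^2+\sigma\chi^2)\,h$$

*for all smooth functions $\chi$ with compact support in $B_{3R/4}$.*

***Proof of Proposition 3.1***: In this proof $c_0$ may depend on $b$. Let $w$ be the positive part of $\xi/(b-1)$. If $\sigma$ is small, then Lemmas 2.1 and 2.2 give

$$1-2w\ge\frac{b-\ell}{2(b-1)}\qquad\text{and}\qquad w^2+|F_A|^2\le c_0h\tag{3.1}$$

on $B_{3R/4}$. Divide (2.5) by $b-1$ and test it against the non-negative Lipschitz function $\chi^2\frac{w}{1-2w}$, which vanishes where $\xi\le0$. Since $\lambda\le b$, the result is

$$\int\Big\langle dw,d\Big(\frac{\chi^2w}{1-2w}\Big)\Big\rangle+\int\chi^2\,\frac{|a|^2w(w-h)}{1-2w}\le c_0\sigma\int\chi^2h.\tag{3.2}$$

The first integrand is

$$\frac{\chi^2|dw|^2}{(1-2w)^2}+\frac{2\chi w\langle d\chi,dw\rangle}{1-2w}\ \ge\ -w^2|d\chi|^2 .$$

The denominator in the test function is chosen to offset the factor $|a|^2$, which vanishes on the vortices. Indeed, $|a|^2=1-2h$, so

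$$\frac{|a|^2w(w-h)}{1-2w}=w(w-h)+\frac{2w(w-h)^2}{1-2w}\ \ge\ \tfrac12(w^2-h^2).$$

Thus (3.1) and (3.2) imply that

$$\int\chi^2w^2\le\int\chi^2h^2+c_0\int(|d\chi|^2+\sigma\chi^2)\,h.\tag{3.3}$$

Finally, $|F_A|\le h+(b-1)w$, and so $|F_A|^2\le b\,(h^2+(b-1)w^2)$ by the Cauchy–Schwarz inequality. This and (3.3) prove the proposition. ∎

## b) Traces of the stress tensor

Use the coordinates on $B_R$ to define the matrix valued function $\mathsf T_{ij}=\sqrt{\det g}\,g^{jl}T_{il}$. Let $\operatorname{div}\mathsf T$ be the vector with components $\partial_j\mathsf T_{ij}$. If $V\subset\mathbb R^n$ is a subspace with Euclidean orthonormal basis $\{v_\alpha\}$, set $\operatorname{tr}_V\mathsf T=\sum_\alpha v_\alpha\cdot\mathsf Tv_\alpha$. The number $p$ below is the one in (1.5).

**Proposition 3.2**: *There is a number $\kappa$ such that every $\kappa^{-1}$-tame solution has the two properties below.*

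- *$|\mathsf T|+R\,|\operatorname{div}\mathsf T|\le\kappa h$ on $B_{3R/4}$.*
- *If $V$ has dimension $p+1$ and $\chi$ is smooth with compact support in $B_{3R/4}$, then*

$$\int\chi^2\operatorname{tr}_V\mathsf T\,dx\ \ge\ \kappa^{-1}\int\chi^2h\,dx-\kappa\int|d\chi|^2h\,dx .$$

***Proof of Proposition 3.2***: The vanishing of the divergence of $T$ says that $\partial_j\mathsf T_{ij}=\frac12\sqrt{\det g}\,T^{jl}\partial_ig_{jl}$. The first bullet follows from this, (2.1) and Lemma 2.2.

The two tensors that are subtracted in (1.3) are non-negative, and their traces are $2|\nabla_Aa|^2$ and $4|F_A|^2$. The $g$-trace of $T$ on any $(p+1)$-plane is therefore at least

$$Q=(p-1)|\nabla_Aa|^2+(p+1)\lambda h^2-(3-p)|F_A|^2.\tag{3.4}$$

Since $|g-g_0|\le\sigma$, it follows that $\operatorname{tr}_V\mathsf T\ge\sqrt{\det g}\,Q-c_0\sigma h$. Now use (2.2) to eliminate $|\nabla_Aa|^2$ from $Q$. If $p=3$, then $Q=2\lambda h+2d^\dagger dh$. If $p=2$, then

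$$Q=\lambda(h+h^2)-|F_A|^2+d^\dagger dh .$$

In the latter case $\ell^2<3\lambda$; this is exactly the condition $\frac13<\lambda<3$. Choose $b>\ell$ with $b^2<3\lambda$ and apply Proposition 3.1. Because $h\le\frac12$ and $b^2\geq\lambda$,

$$\lambda(h+h^2)-b^2h^2\ge\tfrac12(3\lambda-b^2)\,h .$$

In both cases, Lemma 2.2 bounds $|\int\chi^2d^\dagger dh|$ by $c_0\int|\chi||d\chi|h$. Thus there is a positive $\delta$, depending only on $\lambda$, with

$$\int\chi^2\operatorname{tr}_V\mathsf T\,dx\ge\delta\int\chi^2h\,dx-c_0\int\big(|\chi||d\chi|+|d\chi|^2+\sigma\chi^2\big)h\,dx .$$

The second bullet follows when $\sigma$ is small. ∎

# 4. An entropy inequality

This section uses only the Euclidean metric and makes no reference to (1.2). Fix $r\ge1$. Let $\zeta$ be a smooth function with values in $[0,1]$ that equals 1 on $B_{r/4}$, has compact support in $B_{r/2}$, and obeys $|d\zeta|\le8/r$.

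**Proposition 4.1**: *Given $K\ge1$, there is a number $\kappa$, depending only on $n$ and $K$, for which the following holds. Let $h$ be a smooth, positive, integrable function on $B_r$, and let $\mathsf T$ be a smooth matrix valued function on $B_r$. Assume that*

- *$|\mathsf T|+|dh|+r|\operatorname{div}\mathsf T|\le Kh$;*
- *$\int\chi^2\operatorname{tr}_V\mathsf T\ge K^{-1}\int\chi^2h-K\int|d\chi|^2h$ for all $(p+1)$-planes $V$ and all $\chi\in C_c^\infty(B_r)$.*

*Set $\rho=\zeta^2h$, $m=\int\rho$ and $M=\int_{B_r}h$. Then*

$$\int\rho\ln\rho\ \le\ m\ln\big(r^{p-n}m\big)+\kappa M .$$

***Proof of Proposition 4.1***: There are five steps. In them, $c_0$ depends only on $n$ and $K$.

Step 1: Let $G_t(x)=(4\pi t)^{-n/2}\exp(-|x|^2/4t)$, and let $P_t$ denote convolution with $G_t$. For $t>0$, define

$$D=P_t\rho,\qquad u=\ln D,\qquad U=D^{-1}P_t(\zeta^2\mathsf T),\qquad Y=D^{-1}P_t\big(\operatorname{div}(\zeta^2\mathsf T)\big).$$

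Then $|U|\le K$ and

$$\partial_j(DU_{\alpha j})=DY_\alpha.\tag{4.1}$$

Since $\zeta$ has compact support, $D$ has Gaussian decay, while $u$, $U$, $Y$ and their derivatives grow at most polynomially. This justifies the integrations by parts below.

Three facts about these functions are needed:

$$\int D|Y|^2\le c_0r^{-2}M,\qquad\int_0^\infty\!\!\int D|\nabla U|^2\,dx\,dt\le c_0M,\qquad\nabla^2u\ge-\frac1{2t}.\tag{4.2}$$

Here $\nabla^2u$ is the Hessian. For the first, note that $|\operatorname{div}(\zeta^2\mathsf T)|\le c_0r^{-1}\zeta h$ and that $(P_t(\zeta h))^2\le D\,P_t(1_{B_r}h)$. The second holds because $D$ and $DU$ both solve the heat equation, which implies that $\frac{d}{dt}\int D|U|^2=-2\int D|\nabla U|^2$. The third holds because $u+|x|^2/4t$ is the logarithm of the Laplace transform of a positive measure, and so is convex.

The entropy $H(t)=\int D\ln D$ obeys

$$-H'(t)=\int D|du|^2=-\int D\operatorname{tr}(\nabla^2u).\tag{4.3}$$

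Step 2: Let $\gamma=(2K(p+1))^{-1}$. Let $\Omega_t$ be the set where $U$ has at least $p+1$ singular values less than $\gamma$. This step shows that

$$\int_{\Omega_t}D\le c_0t^{-1}M\qquad\text{for }0<t\le r^2.\tag{4.4}$$

If $x\in\Omega_t$, then there is a $(p+1)$-plane $V$ with $\operatorname{tr}_VU(x)\le\frac1{2K}$. Apply the second assumption to this plane and to $\chi_x=\zeta\,G_t(x-\cdot)^{1/2}$. The left side of that inequality is $D(x)\operatorname{tr}_VU(x)$. Hence $D(x)\le2K^2\int|d\chi_x|^2h$.

At any point of $B_r$, the integral of $|d\chi_x|^2$ with respect to $x\in\mathbb R^n$ is at most $c_0(r^{-2}+t^{-1})$. Integrating over $x\in\Omega_t$ therefore gives (4.4).

Step 3: Fix a smooth function $\phi\ge0$ on $\mathbb R$ with $s\phi(s)\le1$ for all $s$ and $s\phi(s)=1$ for $s\ge\gamma^2$. Define the symmetric matrices

$$C=\phi(UU^{T})\qquad\text{and}\qquad N=U^{T}CU=U^TU\,\phi(U^TU).$$

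The matrix $C$ is a smooth function of $U$, so $|C|\le c_0$ and $|\nabla C|\le c_0|\nabla U|$. The eigenvalues of $N$ lie in $[0,1]$. Outside $\Omega_t$, at least $n-p$ of them equal 1. The last inequality in (4.2) and (4.4) therefore give

$$-\int D\operatorname{tr}\big((1-N)\nabla^2u\big)\le\frac1{2t}\int D\operatorname{tr}(1-N)\le\frac{pm}{2t}+\frac{c_0M}{t^2}\tag{4.5}$$

for $t\le r^2$.

Step 4: This step bounds the rest of (4.3). Write (4.1) as $U_{\beta j}\partial_ju=Y_\beta-\partial_jU_{\beta j}$ and differentiate to obtain

$$U_{\beta j}\,\partial_i\partial_ju=\partial_iY_\beta-D^{-1}\partial_j(D\,\partial_iU_{\beta j}).$$

Multiply by $-DC_{\alpha\beta}U_{\alpha i}$ and integrate. Integrating by parts once in each term on the right, and using (4.1) again, gives

$$-\int D\operatorname{tr}(N\nabla^2u)=\int DY_\beta\big(C_{\alpha\beta}Y_\alpha+U_{\alpha i}\partial_iC_{\alpha\beta}\big)-\int D\,\partial_j(C_{\alpha\beta}U_{\alpha i})\,\partial_iU_{\beta j}.$$

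The right side is at most $c_0\int D(|Y|^2+|\nabla U|^2)$. Add this to (4.5), integrate over $t\in[1,r^2]$, and use (4.2). The result is

$$H(1)-H(r^2)\le pm\ln r+c_0M.\tag{4.6}$$

Step 5: Since $|d\rho|\le c_0\zeta h$, the argument for the first inequality in (4.2) gives $-H'(t)\le c_0M$ for all $t$. Moreover $H(t)\to\int\rho\ln\rho$ as $t\to0$. Thus $\int\rho\ln\rho\le H(1)+c_0M$.

At $t=r^2$ one has $D\le r^{-n}m$, and so $H(r^2)\le m\ln(r^{-n}m)$. These two bounds and (4.6) prove the proposition. ∎

# 5. Power law bounds for the energy

## a) Balls with small energy

The next proposition does the work that is done by monotonicity when $\lambda=1$.

**Proposition 5.1**: *There is a number $\kappa$ such that every $\kappa^{-1}$-tame solution with $\int_{B_R}e\le\kappa^{-1}R^{n-p}$ obeys $h+e\le\kappa\exp(-R/\kappa)$ on $B_{R/4}$.*

***Proof of Proposition 5.1***: Take $\sigma$ small enough for Lemmas 2.2 and 2.3 and Proposition 3.2. Parts 1 and 2 show that a $\sigma$-tame solution with $h(0)\ge h_*$ obeys

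$$\int_{B_R}e\ge c_0^{-1}R^{n-p}.\tag{5.1}$$

Part 3 deduces the proposition.

*Part 1*: Set $M(r)=\int_{B_r}h\,dx$ and $\vartheta(r)=r^{p-n}M(r)$. Since $|dh|\le c_0h$ and $h(0)\ge h_*$, the function $h$ is positive on $B_{3R/4}$, and $M(r)\ge c_0^{-1}$ for $r\ge2$.

Fix $r\in[8,\frac12R]$. Lemma 2.2 and Proposition 3.2 verify the assumptions of Proposition 4.1 on $B_r$ with $K=c_0$. Since $\rho\ln\rho\ge-\sqrt\rho$, the second bullet of Lemma 2.3 gives $\int\rho\ln\rho\ge-c_0M(r)$. Proposition 4.1 then says that

$$m\ln(r^{n-p}/m)\le c_0M(r).$$

Now $M(r/4)\le m\le M(r)$. Therefore, if $\vartheta(r)<1$, then

$$\vartheta(r/4)\le\frac{c_0}{\ln(1/\vartheta(r))}\,\vartheta(r).\tag{5.2}$$

Thus, for all sufficiently small $\eta$, the bound $\vartheta(r)\le\eta$ implies that $\vartheta(r/4)\le\eta$. If $\vartheta(\frac12R)\le\eta$, then iteration gives some $r\in[2,8)$ with $\vartheta(r)\le\eta$. For small $\eta$ this contradicts $M(2)\ge c_0^{-1}$. Hence $\vartheta(\frac12R)\ge c_0^{-1}$.

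*Part 2*: The identity (2.2) can be written as

$$\lambda h=|\nabla_Aa|^2+2\lambda h^2-d^\dagger dh\le2e-d^\dagger dh.\tag{5.3}$$

Integrate this against a cut-off function for $B_R$ that equals 1 on $B_{R/2}$ and whose Laplacian is bounded by $c_0R^{-2}$. With $\theta=R^{p-n}\int_{B_R}e$, the result is

$$\vartheta(\tfrac12R)\le c_0\theta+c_0R^{p-n-2}\int_{B_R}h\le c_0\theta+c_0R^{\frac p2-2}\sqrt\theta .$$

The last step uses the Cauchy–Schwarz inequality and $\lambda h^2\le e$. Since $p\le3$, Part 1 implies that $\theta\ge c_0^{-1}$. This is (5.1).

*Part 3*: If $\kappa$ is large, then the solution in the proposition is $\sigma$-tame on each ball $B_{R/2}(x)$ with $x\in B_{R/2}$, and it violates that ball's version of (5.1). Hence $h<h_*$ on $B_{R/2}$. The first bullet of Lemma 2.3 and Lemma 2.2 finish the proof. ∎

## b) Proof of Theorem 1.2

An entire solution obeys $|a|\le1$, by the Keller–Osserman argument. In detail, $v=|a|^2-1$ obeys $d^\dagger dv+\lambda v^2\le0$ where it is positive, while $c_0R^2(R^2-|x|^2)^{-2}$ obeys the opposite inequality on $B_R$. The latter function therefore dominates $v$, and letting $R\to\infty$ gives $v\le0$.

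Suppose that the limit inferior in the theorem is less than the number $\kappa^{-1}$ from Proposition 5.1. Then that proposition applies on a sequence of balls with $R\to\infty$, and it gives $e\equiv0$. ∎

# 6. Proof of Theorem 1.1

The original metric on $X$ is used from now on, and $p=2$. The proof has four parts.

*Part 1*: The maximum principle gives $|a_k|\le1$. Let $h_k=\frac12(1-|a_k|^2)$. Integrating the unscaled form of (5.3) over $X$ bounds $\int_X\varepsilon_k^{-2}h_k$ independently of $k$.

Pass to a subsequence for which the three terms in (1.1) converge weakly to measures $\nu_\nabla$, $\nu_F$ and $\nu_W$, with sum $\nu$, and for which the stress tensors converge weakly. Since $|T_k|\le c_0e_k$, the latter limit has the form $\tau\nu$ with $\tau$ bounded and symmetric. It is divergence free.

For any $\sigma>0$ there is a radius $r_\sigma>0$, depending only on $\sigma$ and $X$, with the following property. If $r\le r_\sigma$ and $k$ is large, then the $k$'th solution on any radius $r$ ball is $\sigma$-tame when it is written in normal coordinates and rescaled by $\varepsilon_k^{-1}$. Indeed $R=r/\varepsilon_k$, and the last condition in (2.1) reads $\varepsilon_k^2r^{-n}\int_{B_r}e_k\le\sigma^2$.

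*Part 2*: Fix $\sigma$ small enough for Proposition 5.1, and let $r\le r_\sigma$. Suppose that the closed ball of radius $r$ about $x$ has $\nu$-measure less than $c_0^{-1}r^{n-2}$. Then Proposition 5.1 gives

$$h_k+\varepsilon_k^2e_k\le c_0\exp\big(-r/(c_0\varepsilon_k)\big)\quad\text{on }B_{r/4}(x)$$

for large $k$, and so $x\notin Z$. This proves the first bullet of the theorem and the exponential decay in the third.

For the Hausdorff convergence, fix any $h_1\in(0,h_*]$. The decay just proved shows that the sets $\{h_k\ge h_1\}$ eventually lie in any neighborhood of $Z$. Conversely, if some ball about $x$ misses these sets for infinitely many $k$, then Lemmas 2.2 and 2.3 show that $\nu$ vanishes near $x$.

The first bullet and the density theorem [Fe, 2.10.19] give

$$\nu\ge c_0^{-1}\,\mathcal H^{n-2}|_Z .\tag{6.1}$$

In particular, $\mathcal H^{n-2}(Z)$ is finite.

*Part 3*: Fix $b>\ell$ and $\sigma\le\kappa_b^{-1}$. If $\chi$ is supported in a ball of radius $\frac34r_\sigma$ and $k$ is large, then Proposition 3.1 says that

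$$\int\chi^2\varepsilon_k^2|F_{A_k}|^2\le\frac{b^2}\lambda\int\chi^2W_k+\kappa_b\int(\varepsilon_k^2|d\chi|^2+\sigma\chi^2)\,\varepsilon_k^{-2}h_k .$$

Use a partition of unity, and let $k\to\infty$, then $\sigma\to0$, then $b\to\ell$. This gives $\nu_F\le L\nu_W$. Consequently $\nu\le\nu_\nabla+(1+L)\nu_W$, and

$$\nu_\nabla+3\nu_W-\nu_F\ \ge\ \nu_\nabla+(3-L)\nu_W\ \ge\ \tfrac{3-L}{1+L}\,\nu .$$

By (3.4), the trace of $T_k$ on any 3-plane is at least $|\nabla_{A_k}a_k|^2+3W_k-\varepsilon_k^2|F_{A_k}|^2$. Apply this to a countable dense family of local, continuous 3-plane fields and pass to the limit. It follows that, $\nu$-almost everywhere,

$$\text{the sum of the three smallest eigenvalues of }\tau\text{ is at least }\tfrac{3-L}{1+L}.\tag{6.2}$$

In particular, $\tau$ has at least $n-2$ positive eigenvalues. All of its eigenvalues are at most 1 because $T_k\le e_kg$.

*Part 4*: The following is Theorem 1.3 of [ADHR], applied to the operator $(\mathsf M,\mathsf m)\mapsto\operatorname{div}\mathsf M-\mathsf m$.

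*Let $\mathsf M$ be a matrix valued Radon measure on an open set in $\mathbb R^n$ whose divergence is a Radon measure. On any Borel set with zero $(n-2)$-dimensional integral geometric measure, the matrix $d\mathsf M/d|\mathsf M|$ has rank less than $n-2$ at $|\mathsf M|$-almost every point.*

This applies to $\tau\nu$ in any coordinate chart. With Part 3, it shows that $\nu$ vanishes on all such Borel sets. These include the $\mathcal H^{n-2}$-null sets. By the Besicovitch–Federer theorem [Fe, 3.3.13], they also include the purely unrectifiable part of $Z$. Together with (6.1), this proves the second bullet of the theorem.

At $\nu$-almost every $x$, the rescalings of $\tau\nu$ about $x$ converge to $\Theta(x)\tau(x)\,\mathcal H^{n-2}|_{T_xZ}$. This limit is divergence free, which forces $\tau(x)$ to annihilate the normal plane. The remaining $n-2$ eigenvalues are positive by Part 3, so (6.2) says that the smallest of them is at least $\frac{3-L}{1+L}$. This proves the last bullet. ∎

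# 7. Proof of Theorem 1.3

The solutions are minimizers in a class of pairs with a screw symmetry. The symmetry forces a double vortex to be nearly round over one part of a sphere, and allows it to have less energy elsewhere. The limit density is then not constant.

## a) The planar double vortex

Let $(\rho,\varphi)$ be polar coordinates on $\mathbb R^2$, and write $\nabla_A=d-i\mathsf A$. The $\varepsilon=1$ energy of a rotationally symmetric pair $\mathsf A=\beta(\rho)d\varphi$, $a=f(\rho)e^{2i\varphi}$, with $\beta(0)=0$, is

$$2\pi\int_0^\infty\Big(f'^2+\frac{(2-\beta)^2f^2}{\rho^2}+\frac{\beta'^2}{\rho^2}+\frac\lambda4(1-f^2)^2\Big)\rho\,d\rho.\tag{7.1}$$

Let $\mathcal E_*$ be the infimum of (7.1). Two published facts are used.

- The infimum is attained by a smooth solution, the 2-vortex, for which $1-f$ and $2-\beta$ decay exponentially (see [BC] and [JT]).
- If $\lambda>1$, then the Hessian of the full planar energy at the 2-vortex has a negative direction. This is the theorem of Gustafson and Sigal [GS].

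Perturb the 2-vortex in a compactly supported negative direction, and then cut it off at a large radius. This gives a smooth pair $(\mathsf A^1,a^1)$ with energy $\mathcal E_1<\mathcal E_*$ that equals $(2d\varphi,e^{2i\varphi})$ outside a disk. Let $(\mathsf A^0,a^0)$ be any smooth, rotationally symmetric pair with the same form outside a disk. For $t\in[0,1]$, let $(\mathsf A^t,a^t)$ be the linear interpolation between the two.

## b) The sequence

Write $X=S^2\times\Sigma$. Let $o$ be the north pole of the first factor and let $\varphi$ be its longitude. Give $\Sigma$ coordinates $(s,\theta)$ in which its metric is $ds^2+\sin^2\!s\,d\theta^2$.

Let $E$ be the pull-back of the degree 2 bundle on the first factor. Trivialize it away from the south pole of that factor in such a way that the section $e^{2i\varphi}$ extends smoothly over the south pole. For each positive integer $k$, let the circle act on $X$ by

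$$(\varphi,\theta)\mapsto(\varphi+k\alpha,\ \theta+\alpha),\qquad\alpha\in\mathbb R/2\pi\mathbb Z.\tag{7.2}$$

Lift this action to $E$ so that the section $e^{2i\varphi}$ is invariant. Set $\varepsilon_k=c/k$, where $c>0$ is chosen below.

Let $(A_k,a_k)$ minimize the $\varepsilon_k$ energy among invariant pairs. A minimizer exists by the direct method. Indeed, truncating to $|a|\le1$ does not increase the energy, the Coulomb gauge relative to an invariant connection is reached by an invariant gauge transformation, and $H^1(X;\mathbb R)=0$. Averaging variations over the circle shows that the minimizer is a weak solution to (1.2). It is smooth by elliptic regularity, as in the appendix of [PS].

To bound its energy, fix a small $\delta>0$ and a smooth function $t(s)\in[0,1]$ that is 0 where $\sin s\le\frac12\delta$ and 1 where $\sin s\ge\delta$. Let $z$ be a complex normal coordinate at $o$. Define an invariant pair by

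$$a=e^{2ik\theta}\,a^{t(s)}(e^{-ik\theta}z/\varepsilon_k),$$

with connection form the pull-back of $\mathsf A^{t(s)}$ by $z\mapsto e^{-ik\theta}z/\varepsilon_k$ at fixed $(s,\theta)$. This pair is smooth, because it does not depend on $\theta$ where $t=0$. Its energy density is supported where $|z|\le C\varepsilon_k$. Here and in the next paragraph, $C$ depends only on the two planar pairs and $\lambda$.

The terms in the energy with no derivative along $\Sigma$ contribute at most $4\pi\mathcal E_1+C\delta^2+o(1)$ as $k\to\infty$. The $s$-derivatives contribute $o(1)$. The $\theta$-derivatives contribute at most $Ck^2\varepsilon_k^2\delta^{-2}=Cc^2\delta^{-2}$. Choose $\delta$ small and then $c$ small, so that

$$\limsup_{k\to\infty}\int_Xe_k<4\pi\mathcal E_*.\tag{7.3}$$

Let $\nu$ and $Z$ be given by Theorem 1.1 for a subsequence.

## c) The limit is not stationary

Suppose that $\nu$ is the weight of a stationary 2-varifold. Its density is positive, so by Allard's rectifiability theorem [Al] this is the rectifiable varifold defined by $Z$ and $\Theta$. The four parts below derive a contradiction.

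*Part 1*: The circles in (7.2) become dense in the torus of rotations of $\varphi$ and $\theta$. Hence $\nu$ and $Z$ are invariant under that torus. Since $\mathcal H^2(Z)<\infty$, the set $Z$ contains at most countably many 2-dimensional orbits.

Let $v$ be a vector field on $\Sigma$ that vanishes near its poles. Test stationarity with $\eta v$, where $\eta$ is a rotationally symmetric cut-off function on the first factor that equals 1 near $o$. The derivative of $\eta$ along each orbit is zero. Shrinking the support of $\eta$ to $o$ therefore gives

$$\int_{\{o\}\times\Sigma}\operatorname{div}_\Sigma v\;d\nu=0 .$$

Thus $\nu$ has a constant density $\Theta_0\ge0$ on $\{o\}\times\Sigma$. By (7.3),

$$\Theta_0<\mathcal E_*.\tag{7.4}$$

Let $\Delta$ be the closed northern hemisphere of the first factor. Let $\mathcal E_k(s)$ be the integral of $e_k$ over the slice $\Delta\times\{(s,\theta)\}$; it does not depend on $\theta$. The push-forward of $\nu|_{\Delta\times\Sigma}$ by $s$ is, on $(0,\pi)$, the sum of $2\pi\Theta_0\sin s\,ds$ and countably many atoms. Fatou's lemma on closed intervals and Lebesgue's differentiation theorem give

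$$\liminf_{k\to\infty}\mathcal E_k(s)\le\Theta_0\quad\text{for almost every }s.\tag{7.5}$$

*Part 2*: Fix $s\in(0,\pi)$ such that $Z$ has no 2-dimensional orbit at latitude $s$. This excludes only countably many values. This part shows that $a_k$ has winding number 2 on the boundary of the slice when $k$ is large.

Let $\mathcal B$ be a closed band about the equator of the first factor. The product of $\mathcal B$ with the latitude $s$ circle is disjoint from $Z$, so $h_k$ and $|J_k|$ are exponentially small there. Let $d_1$ and $d_2$ be the winding numbers of $a_k$ on this set in the $\varphi$ and $\theta$ directions. Invariance under (7.2) says that

$$kd_1+d_2=2k.$$

Where $a_k\neq0$, the form $\mathsf A_k+|a_k|^{-2}J_k$ is $d\arg a_k$. By (2.3), $d(\mathsf A_k+J_k)=2h_k\omega_k+\psi_k$, and the norm of this form is at most $c_0e_k$. Apply Stokes's theorem to the caps $\{z\}\times\{s'\le s\}$ and average over $z\in\mathcal B$. With (7.3), this bounds $|d_2|$ independently of $k$. Hence $d_1=2$ for large $k$.

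*Part 3*: By (7.5) and Part 2, one can pass to a further subsequence and choose $s_k\to0$ so that the slice at $(s_k,0)$ has $\mathcal E_k(s_k)\le\Theta_0+o(1)$ and has boundary winding number 2.

Rescale by $\varepsilon_k^{-1}$. Lemma 2.2 then bounds $|F_{A_k}|$ and $|\nabla_{A_k}a_k|$ uniformly on $X$. Elliptic estimates in local Coulomb gauges bound all higher derivatives.

The tensors $h_k$, $\omega_k$ and $J_k$ are invariant under (7.2), so their $\varphi$-derivatives are $-k^{-1}$ times their $\theta$-derivatives. On the chosen slice, the vector $k^{-1}\partial_\theta$ has rescaled length $c^{-1}\sin s_k$, which tends to zero. Thus the restrictions of these three tensors to the slice have $\varphi$-derivatives that tend to zero uniformly.

Suppose that $|a_k|\le\frac12$ at a point of the slice with rescaled distance $\rho$ from $o$. For large $k$, it follows that $h_k\ge\frac14$ on the whole circle through that point. The bound on $|dh_k|$ then gives $\mathcal E_k(s_k)\ge c_0^{-1}\rho$. Consequently there is a number $\rho_0$, independent of $k$, such that $|a_k|>\frac12$ where $\rho\ge\rho_0$. The winding number of $a_k$ is 2 on all circles in that region.

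*Part 4*: Center the rescaled solutions at $(o,s_k,0)$. After gauge transformations, a subsequence converges smoothly on compact sets to a solution on $\mathbb R^2\times\mathbb R^2$. Its restriction to $\mathbb R^2\times\{0\}$ has energy at most $\Theta_0$. By Part 3, the function $f=|a|$ and the forms $\omega$ and $J$ are rotationally symmetric on that plane.

Let $2\pi\beta(\rho)$ be the integral of $\omega$ over the disk of radius $\rho$. The winding number condition says that

$$J(\partial_\varphi)=(2-\beta)f^2\tag{7.6}$$

for $\rho\ge\rho_0$. In a Coulomb gauge, (1.2) on $\mathbb R^4$ is an analytic elliptic system, so its solutions are real analytic (see Chapter 6 of [Mo]). Both sides of (7.6) are therefore analytic in $\rho$, and (7.6) holds for all $\rho>0$.

It follows that $|\nabla_Aa|^2\ge f'^2+\rho^{-2}(2-\beta)^2f^2$ almost everywhere on the plane, while $|\omega|=|\beta'|/\rho$ there. The energy on the plane is thus at least the value of (7.1) on $(f,\beta)$. This gives $\Theta_0\ge\mathcal E_*$, which contradicts (7.4). ∎
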